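\documentclass[12pt]{amsart}
\usepackage[marginratio=1:1,scale=0.75]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
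\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Real}{Re}

\title{Fibering mapping class groups via theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g=3$ and $n\geq 0$, or let $(g,n)=(4,0)$, and put $d=3g-3+n$. We show that a finite \'etale cover of the moduli space $\CM_{g,n}$ immerses into an abelian variety. The immersion is defined by explicit $1$-forms, obtained by restricting theta functions of order two and three to the curve. We deduce that a finite index subgroup of the mapping class group $\Mod_{g,n}$ surjects onto $\BZ$ with kernel of type $F_{d-1}$. This is the strongest finiteness property that its $L^2$-Betti numbers allow. We also show that the points of the cover over a number field are never Zariski dense.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The fibering problem.}
Let $\Mod_{g,n}$ be the pure mapping class group of a surface of genus $g$ with $n$ punctures. It is the fundamental group of the moduli stack $\CM_{g,n}$ of smooth pointed complex curves, which is aspherical of dimension $d=3g-3+n$. A group is \emph{of type $F_k$} if it has a classifying space with finite $k$-skeleton. An \emph{$F_k$-fibration} of a group is a surjection onto $\BZ$ whose kernel is of type $F_k$. For $k=1$ one speaks of an \emph{algebraic fibration}; by Stallings \cite{Sta}, for irreducible $3$-manifolds this is the group-theoretic form of a fibration over the circle.

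If a finite index subgroup of $G$ has an $F_k$-fibration, then the $L^2$-Betti numbers of $G$ vanish in degrees $\leq k$ \cite[Theorem 7.2]{Luc}. For virtually RFRS groups, Kielak \cite{Kie} proved the converse when $k=1$, and Fisher \cite{Fis} proved a homological converse for all $k$. The only non-zero $L^2$-Betti number of $\Mod_{g,n}$ is the one in degree $d$ \cite{McM,HZ}, \cite[Appendix D]{Kid}. This leaves room for the following.

\begin{problem*}
Let $g\geq 3$. Does a finite index subgroup of $\Mod_{g,n}$ have an algebraic fibration? Does one have an $F_{d-1}$-fibration?
\end{problem*}

The theorems of Kielak and Fisher do not apply. For $g\geq3$, powers of Dehn twists vanish in the rational abelianization of every finite index subgroup \cite{Bri,Put}, so $\Mod_{g,n}$ is not virtually RFRS. In fact the expected answer has been negative, since Ivanov's conjecture \cite{Iva} predicts that no finite index subgroup maps onto $\BZ$ at all.

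We answer both questions affirmatively for all surfaces of genus three and for the closed surface of genus four.

\begin{thm*}[Fibering]
Let $g=3$ and $n\geq 0$, or let $(g,n)=(4,0)$. Then a finite index subgroup of $\Mod_{g,n}$ has an $F_{d-1}$-fibration. No finite index subgroup has an $F_d$-fibration.
\end{thm*}

The Birman exact sequence then gives
\begin{cor*}
For every $n\geq0$, a finite index subgroup of $\Mod_{4,n}$ has an $F_8$-fibration.
\end{cor*}

In particular Ivanov's conjecture does not hold in these genera. A single holomorphic $1$-form on a finite cover of the moduli space would suffice for that. To control the kernel we need enough $1$-forms to span every cotangent space, and we need them to be holomorphic at the boundary. This is the content of our geometric result.

\begin{thm*}[Immersion]
Let $g=3$ and $n\geq 0$, or let $(g,n)=(4,0)$. There exist a smooth connected quasi-projective variety $S$, a finite \'etale morphism $S\to\CM_{g,n}$, and an unramified morphism from $S$ to an abelian variety.
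\end{thm*}

Combined with a theorem of Faltings, it shows that $S$ has no Zariski dense set of points over any number field (Corollary \ref{cor:rational}).

In genus two, finite index subgroups surject onto non-abelian free groups \cite{Kor}. In higher genus the earlier results that we know of go in the opposite direction. The first Betti number of a finite index subgroup vanishes if the subgroup contains the Torelli group \cite{Hai} or the Johnson kernel \cite{Put}. It also vanishes if the subgroup contains a term of the lower central series of the Torelli group and $g$ is large compared with that term \cite{EH,CEP}.

The passage from holomorphic $1$-forms to finiteness properties of kernels has a history for compact K\"ahler manifolds, see \cite{Sim,DPS,FV}. The closest model for our argument is the work of Llosa Isenrich and Py \cite{LIP}, who fibered certain cocompact complex hyperbolic lattices by means of an Albanese immersion.

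\subsection{The strategy}
A cotangent vector to $\CM_g$ at a curve $C$ is a quadratic differential on $C$. Let $M$ be a line bundle of degree $g$ on $C$. The map
\[
a_M\colon C\to \Pic^{g-1}(C),\qquad x\mapsto M(-x)
\]
pulls the theta bundle back to $M$. If $g=4$ and $M^3\cong\omega_C^2$, theta functions of order three therefore restrict to quadratic differentials. If $g=3$, the same is true of theta functions of order two, after multiplying by the section of an odd theta characteristic.

Now let $C$ vary. The bundle of theta functions of a given order is flat with finite monodromy up to a power of the Hodge line bundle $\lambda$. The identification of the pulled back theta bundle with $M$ involves another power of $\lambda$. In the two cases above these powers cancel. We thus get $1$-forms on a finite cover of $\CM_g$, and a short argument with translates of the theta divisor shows that they span the cotangent bundle (Section \ref{sec:forms}).

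In Section \ref{sec:boundary} we compute the orders of these forms along the boundary. Along the divisor of irreducible nodal curves there is a second exact cancellation, and the forms turn out to be holomorphic. This proves the immersion theorem for $\CM_3$ and $\CM_4$. We reach $\CM_{3,1}$, and from there $\CM_{3,n}$, by restricting the genus four forms to curves with an elliptic tail.

Finally, the real part of a suitable linear combination of the forms is the differential of a circle-valued stratified Morse function. Crossing one of its critical values attaches only cells of dimension at least $d$ (Section \ref{sec:morse}).

\subsection{The supercurrent.}
Our formulas have an interpretation in conformal field theory, which the proofs do not use. In a topologically twisted $N=2$ superconformal theory \cite{EY}, one of the two supercurrents has weight two, so its one-point functions are quadratic differentials. For the minimal models of central charge $1$ and $3/2$, charge conservation allows such one-point functions in genus $4$ and $3$ respectively. Both models have free field realizations (see \cite{Wat} for the first), and the bosonization formulas of \cite{VV} express the correlators through theta functions. The forms \eqref{eq:eta} below are algebro-geometric versions of these expressions.

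\subsection{Some remarks}
(1) We prove nothing for $g\geq5$. For $\Mod_{4,n}$ with $n>0$ we do not know whether $F_8$ can be improved.

(2) In genus four, Lemma \ref{lem:separating} shows that a Dehn twist about a curve separating two halves of genus two multiplies our forms by a primitive cube root of unity. So the subgroup fixing them does not contain the Johnson kernel, as \cite{Put} requires.

(3) We do not decide whether a finite index subgroup in genus three or four surjects onto a non-abelian free group.

\section{Prerequisites}\label{sec:prereq}

\subsection{Equivariant line bundles}
Let $g\geq3$. We write $\CT$ for Teichm\"uller space, $\pi\colon\CC\to\CT$ for the universal curve, $\omega$ for the relative dualizing sheaf, and $\lambda=\det\pi_*\omega$. Pullbacks along $\pi$ are omitted from the notation. Since $\CT$ is contractible and Stein, all line bundles on it are trivial, and nowhere vanishing functions on it have roots of all orders.

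We call a line bundle on $\CT$ or $\CC$ \emph{equivariant} if it carries a compatible action of a finite central extension of a finite index subgroup of $\Mod_g$. A function, section or isomorphism is \emph{invariant} if it is preserved after passing to a further finite index subgroup or finite central extension.

An equivariant line bundle has finitely many $N$-th roots up to isomorphism, and their automorphisms are roots of unity. Hence these roots are equivariant. In particular $\lambda^e$ makes sense for $e\in\BQ$. Likewise, a section or isomorphism is invariant as soon as one of its powers is. An invariant section of $\omega^2$ is fixed by a finite index subgroup of $\Mod_g$.

Let $\Gamma\subset\Mod_g$ be a torsion-free subgroup of finite index and let $S=\CT/\Gamma$. Denote by $S^*$ the normalization in $S$ of the closure of the Jacobian locus in the Satake compactification of $\mathcal A_g$. It is a normal projective variety containing $S$ as an open subset. As $g\geq3$, the complement $S^*\setminus S$ has codimension at least two. Hartogs' theorem gives the following.

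\begin{lem}\label{lem:constant}
Every invariant holomorphic function on $\CC$ is constant.\qed
\end{lem}

\subsection{The determinant of cohomology}
For a line bundle $M$ on a family of nodal curves $\pi$, put $D(M)=\det R\pi_*M$. We use the Riemann--Roch isomorphism of Deligne and the relation of Mumford, see \cite{Del87} and \cite[Chapter XIII, \S\S5, 7]{ACG}:
\begin{equation}\label{eq:RR}
D(M)^2\cong\lambda^2\otimes\langle M,M\otimes\omega^{-1}\rangle,\qquad
\langle\omega,\omega\rangle\cong\lambda^{12}(-\Delta).
\end{equation}
Here $\langle\ ,\ \rangle$ is the Deligne pairing, the second formula is for stable curves, and $\Delta$ is the boundary divisor. Both isomorphisms commute with base change, up to sign.

For a line bundle $F$ of degree $g-1$ on the fibers, $D(F)^{-1}$ has a canonical section, which vanishes where $h^0(F)>0$. This defines the theta divisor $W\subset\Pic^{g-1}$. On a nodal family we call it the \emph{determinantal divisor}. If $M$ has degree $g$, then on the smooth locus of $\pi$ the map $a_M(x)=M(-x)$ comes with a canonical isomorphism
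\begin{equation}\label{eq:abel}
a_M^*\CO(W)\cong M\otimes D(M)^{-1}.
\end{equation}

\subsection{Theta functions}\label{ssec:theta}
A symplectic basis of $H_1$ determines normalized differentials $\omega_1,\dots,\omega_g$, a frame $v=\omega_1\wedge\dots\wedge\omega_g$ of $\lambda$, and a period matrix $\tau$. For $a,b\in\BQ^g$ and $m\geq1$ set
\begin{align*}
\Theta^m_{a,b}(z)&=\sum_{k\in\BZ^g+a}\exp\bigl(\pi i m\,k^T\tau k+2\pi i m\,k^T(z+b)\bigr),\\
E_{a,b}(z)&=\exp\bigl(\pi i\,a^T\tau a+2\pi i\,a^T(z+b)\bigr).
\end{align*}
We write $\theta_{a,b}=\Theta^1_{a,b}$ and $\theta=\theta_{0,0}$. Directly from the definitions,
\begin{equation}\label{eq:shift}
\begin{aligned}
E_{a,b}(z)^m\,\Theta^m_{u,0}(z+\tau a+b)&=\Theta^m_{u+a,b}(z),\\
E_{a,b}(z+\tau a'+b')\,E_{a',b'}(z)&=\text{const}\cdot E_{a+a',b+b'}(z).
\end{aligned}
\end{equation}

By Riemann's theorem, $P=\Pic^{g-1}(\CC/\CT)$ is identified with the family of tori $\BC^g/(\BZ^g+\tau\BZ^g)$ so that $W=\{\theta=0\}$. Theta characteristics correspond to the half-periods $\tau\eps+\eps'$ with $\eps,\eps'\in\frac12\BZ^g$. We need three consequences of the transformation law of theta functions, see \cite[Chapters II, V]{Igu} and \cite[Chapters I, II]{Fay}.

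\begin{enumerate}
\item[(T1)] For $u\in\frac1m\BZ^g/\BZ^g$, the expressions
\[
\bigl(\Theta^m_{u,0}/\theta^m\bigr)\,v^{(1-m)/2}
\]
are invariant sections of $\CO(mW)\otimes\lambda^{(1-m)/2}$ on $P$. They restrict to a basis of sections on every fiber. Their $\BC$-linear span does not depend on the symplectic basis.
\item[(T2)] For $a,b\in\BQ^g$, some power of $\theta_{a,b}/\theta$ is an invariant meromorphic function on $P$.
\item[(T3)] Let $\delta=\tau\eps+\eps'$ be an odd theta characteristic. Then
\[
\varphi_\delta=\sum_j\frac{\partial\theta_{\eps,\eps'}}{\partial z_j}(0)\,\omega_j\,v^{1/2}
\]
is an invariant section of $\omega\otimes\lambda^{1/2}$, independent of the basis up to a root of unity. On a curve with $h^0(\delta)=1$, it is a non-zero multiple of the square of the section of $\delta$.
\end{enumerate}
The last assertion of (T1) can be checked on the generators $\tau\mapsto\tau+B$ and $\tau\mapsto-\tau^{-1}$ of $\Sp_{2g}(\BZ)$. The first shifts $z$ by a half-period and rescales each $\Theta^m_{u,0}$ by a constant. The second acts by a finite Fourier transform in $u$, by Poisson summation.

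\section{One-forms on Teichm\"uller space}\label{sec:forms}

\subsection{Roots}
From now on $g\in\{3,4\}$. We put $r=4$ if $g=3$ and $r=3$ if $g=4$, and set
\[
m=g-1,\qquad t=\frac{r-1}{r}=\frac{g}{2m},\qquad e=1-6t(1-t).
\]
Thus $(t,e)=(\frac34,-\frac18)$ for $g=3$, and $(t,e)=(\frac23,-\frac13)$ for $g=4$.

A \emph{root} is a line bundle $M$ on $\CC$ together with an isomorphism $M^r\cong\omega^{r-1}$. It has degree $g$, and we think of it as $\omega^t$. There are $r^{2g}$ roots, and any two differ by an $r$-torsion section of the Jacobian.

By \eqref{eq:RR} we have $D(M)^{2r^2}\cong\lambda^{2r^2}\otimes\langle\omega,\omega\rangle^{-(r-1)}\cong\lambda^{2r^2e}$. We fix a $2r^2$-th root $D(M)\cong\lambda^e$ of this isomorphism. Then \eqref{eq:abel} becomes an invariant isomorphism
\begin{equation}\label{eq:abel2}
a_M^*\CO(W)\cong M\otimes\lambda^{-e}.
\end{equation}

On the universal cover of $\CC$, choose a lift $z_M$ of $a_M$ to $\BC^g$. The pullback of $\CO(W)$ to $\BC^g\times\CT$ has a frame in which the canonical section equals $\theta$. Let $\Phi_M$ be the image of this frame under \eqref{eq:abel2}. It is a nowhere vanishing section of $M\otimes\lambda^{-e}$ on the universal cover of $\CC$.

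\begin{lem}\label{lem:change}
Let $M$ and $M_0$ be roots, and write $z_M=z_{M_0}+\tau a+b$ with $a,b\in\frac1r\BZ^g$. Then, as sections of $\omega^{r-1}\otimes\lambda^{-re}$,
\[
\Phi_M^{\,r}=\textup{const}\cdot\bigl(E_{a,b}(z_{M_0})\,\Phi_{M_0}\bigr)^r .
\]
\end{lem}
\begin{proof}
Let $T$ be the translation of $P$ by $\tau a+b$, so that $a_M=T\circ a_{M_0}$. Take $N$ sufficiently divisible. By (T2), the function $(\theta_{a,b}/\theta)^N$ is invariant, and its divisor is $N\,T^*W-NW$. It therefore defines an invariant isomorphism $T^*\CO(NW)\cong\CO(NW)$. By \eqref{eq:shift}, this isomorphism is multiplication by $E_{a,b}^N$ in our frames.

Pulling back by $a_{M_0}$ and using \eqref{eq:abel2}, we obtain an invariant automorphism of $\omega^{Nt}\otimes\lambda^{-Ne}$ which sends $\Phi_M^N$ to $(E_{a,b}(z_{M_0})\Phi_{M_0})^N$. It is constant by Lemma \ref{lem:constant}.
\end{proof}

\subsection{Construction of the forms}
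If $g=4$, we call every root \emph{admissible} and put $\sigma_M=1$.

If $g=3$, then $\delta_M=\omega^2\otimes M^{-2}$ is a theta characteristic, and every theta characteristic arises in this way. We call $M$ \emph{admissible} if $\delta_M$ is odd. In that case $h^0(\delta_M)=1$ on every fiber by Clifford's theorem. By (T3), $\varphi_{\delta_M}=\sigma_M^2$ for an invariant section $\sigma_M$ of $\delta_M\otimes\lambda^{1/4}$, which is non-zero on every fiber.

\begin{defn}
For an admissible root $M$ and $u\in\frac1m\BZ^g/\BZ^g$, put
\begin{equation}\label{eq:eta}
\eta_{M,u}=\Theta^m_{u,0}(z_M)\;\Phi_M^m\;\sigma_M\;v^{(1-m)/2}.
\end{equation}
\end{defn}

In other words, we pull back a section from (T1) by $a_M$, apply \eqref{eq:abel2}, and multiply by $\sigma_M$. The result is an invariant holomorphic section on $\CC$ of the line bundle
\begin{align*}
(M\otimes\lambda^{1/3})^3\otimes\lambda^{-1}&=\omega^2&&\text{if }g=4,\\
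(M\otimes\lambda^{1/8})^2\otimes\lambda^{-1/2}\otimes(\delta_M\otimes\lambda^{1/4})&=\omega^2&&\text{if }g=3.
\end{align*}
Since $\pi_*\omega^2=\Omega^1_\CT$, each $\eta_{M,u}$ is a holomorphic $1$-form on $\CT$ fixed by a finite index subgroup of $\Mod_g$. For fixed $M$, the span of these forms does not depend on the symplectic basis.

\subsection{Generation of the cotangent bundle}
The next lemma is well known, compare \cite{PP}. We include a direct proof.

\begin{lem}\label{lem:surj}
Let $C$ be a smooth curve of genus $\gamma\geq1$, let $M$ be a line bundle of degree $\gamma$ on $C$, and let $k\geq2$. Then the map $a_M^*\colon H^0(\Pic^{\gamma-1}(C),\CO(kW))\to H^0(C,M^k)$ is surjective.
\end{lem}
\begin{proof}
Let $D$ be a non-special effective divisor of degree $\gamma$. The translate
\[
W_D=\{F: h^0(F\otimes M^{-1}(D))>0\}
\]
of $W$ satisfies $a_M^*W_D=D$. Choose general effective divisors $D_1,\dots,D_{k-1}$ of degree $\gamma$. Then $M^k(-D_1-\dots-D_{k-1})$ is a general line bundle of degree $\gamma$, so it equals $\CO(D_k)$ with $D_k$ effective and non-special. By the theorem of the square $\sum W_{D_j}\in|kW|$, and this divisor pulls back to $\sum D_j$. Such sums form a family of dimension $(k-1)\gamma=\dim|M^k|$. Hence the image of $a_M^*$ has full dimension.
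\end{proof}

\begin{prop}\label{prop:generation}
The forms $\eta_{M,u}$ span the cotangent space of $\CT$ at every point.
\end{prop}
\begin{proof}
Let $C$ be a fiber of $\pi$. For $g=4$, the forms attached to a single root span $H^0(C,\omega_C^2)$ by (T1) and Lemma \ref{lem:surj}.

For $g=3$, the forms attached to $M$ span the four-dimensional space $H^0(\omega_C^2(-D))$, where $D$ is the effective divisor in $|\delta_M|$. We can find two odd theta characteristics whose divisors $D$ and $D'$ are disjoint. If $C$ is a plane quartic, take any two bitangents. If $C$ is hyperelliptic, take two disjoint pairs of Weierstrass points. The two subspaces then intersect in $H^0(\omega_C^2(-D-D'))$. This has dimension two, because $\omega_C^2(-D-D')$ has degree four and is not isomorphic to $\omega_C$. So the two subspaces span the six-dimensional space $H^0(\omega_C^2)$.
\end{proof}

\section{The forms at the boundary}\label{sec:boundary}

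\subsection{Notations}
Let $C_0$ be a stable curve of genus $g$ with one node. Let $B$ be a small polydisc carrying its Kuranishi family, and let $\Delta=\{q=0\}\subset B$ be the boundary. The total space of the family is smooth. We map the universal cover of $B\setminus\Delta$ to $\CT$, and regard the objects of Section \ref{sec:forms} as multivalued objects on this family.

We are free to choose the symplectic basis. If the node is separating, we take the union of symplectic bases of the two sides, and then $\tau$ is holomorphic on $B$. Otherwise we take the vanishing cycle as the first $A$-cycle. Then $\tau_{11}-\frac{1}{2\pi i}\log q$ and all other entries of $\tau$ are holomorphic on $B$. In both cases $\omega_1,\dots,\omega_g$ is a frame of $\pi_*\omega$ on $B$, see \cite[Chapter III]{Fay}.

Consider a multivalued section of a product of rational powers of $\omega$ and $\lambda$, near a smooth point of $C_0$. We say that it has \emph{order $\geq\nu$} if its coefficient in a holomorphic frame is $O(|q|^\nu)$ in every sector. It has \emph{order $\nu$} if this coefficient is $q^\nu$ times a unit. In the computations with \eqref{eq:RR} we write line bundles additively and allow rational coefficients.

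\subsection{A separating node}

\begin{lem}\label{lem:separating}
Let $C_0=C_1\cup C_2$, where $C_1$ has genus $\gamma$, and let $M$ be a root. Near a point of $C_2$ other than the node, $z_M$ is holomorphic and $\Phi_M$ has order
\[
\nu=\frac{\gamma(\gamma-1)}{2m^2}.
\]
\end{lem}
\begin{proof}
Denote also by $C_1$ the divisor in the total space swept out by the components of genus $\gamma$. Put
\[
c=t(2\gamma-1)-\gamma=\frac{2\gamma-g}{2m},
\]
so that $rc\in\BZ$. The line bundle $\omega^{r-1}(rc\,C_1)$ has multidegree $(r\gamma,r(g-\gamma))$. The relative Jacobian is an abelian scheme over $B$, so this bundle has $r^{2g}$ roots of order $r$ on the whole family. Hence $M$ is the restriction of one of them, which we write as $\ol M=t\omega+cC_1$. It has multidegree $(\gamma,g-\gamma)$.

For $x\in C_2$ the bundle $\ol M(-x)$ has multidegree $(\gamma,g-\gamma-1)$. The corresponding component of the relative Picard scheme is a torsor under the relative Jacobian. Its $2$-division points of $\omega(-C_1)$ are \'etale over $B$, so Riemann's identification extends to it. Thus $z_M$ is holomorphic.

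A general line bundle of this multidegree on $C_0$ has no sections. So the determinantal divisor has no component over $\Delta$, and neither has the divisor of $\theta$. The two divisors therefore agree. It follows from \eqref{eq:abel} that $\Phi_M$ is a frame of $\ol M\otimes D(\ol M)^{-1}$.

We have $\langle C_1,\omega\rangle=(2\gamma-1)\Delta$ and $\langle C_1,C_1\rangle=-\Delta$, compatibly with the trivializations away from $\Delta$. Then \eqref{eq:RR} gives
\begin{align*}
D(\ol M)&=\lambda+\tfrac12\bigl\langle t\omega+cC_1,\ (t-1)\omega+cC_1\bigr\rangle\\
&=e\lambda+\tfrac12\bigl(t(1-t)+(2t-1)(2\gamma-1)c-c^2\bigr)\Delta .
\end{align*}
Substituting $t=g/2m$ and $2t-1=1/m$, the coefficient of $\Delta$ becomes
\[
\frac{g(g-2)+(2\gamma-g)(2\gamma+g-2)}{8m^2}=\nu .
\]
Away from $C_1$ we thus have $\ol M-D(\ol M)=t\omega-e\lambda-\nu\Delta$, and a frame of this bundle has order $\nu$.
\end{proof}

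\subsection{A non-separating node}
Now let $C_0$ be irreducible. The relative Jacobian over $B$ is semiabelian. We use the coordinates $w\in\BC^g$ dual to $\omega_1,\dots,\omega_g$ on it. The torus $\BC^*$ of the special fiber is the direction of $w_1$. The defining series shows that for bounded $w$
\begin{equation}\label{eq:order}
\Theta^k_{a,b}(w)\ \text{ has order }\ \geq\ \frac k2\,\min_{j\in\BZ}\,(j+a_1)^2 ,
\end{equation}
and the same bound holds for its derivatives in $w$.

\begin{lem}\label{lem:half}
Let $\kappa=\tau\eps+\eps'$ be a theta characteristic that extends to a line bundle on the family over $B$. Then $\eps_1\in\frac12+\BZ$. If we identify $\Pic^{g-1}$ with the Jacobian by means of $\kappa$, the determinantal divisor has equation $q^{-1/8}\theta_{\eps,\eps'}(w)=0$.
\end{lem}
\begin{proof}
The determinantal divisor has no component over $\Delta$, and away from $\Delta$ it is the divisor of $\theta_{\eps,\eps'}(w)$.

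Suppose $\eps_1\in\BZ$. Then $\theta_{\eps,\eps'}$ is holomorphic along $\Delta$, and its value there is a non-zero function independent of $w_1$. So the determinantal divisor of $C_0$ misses a general $\BC^*$-orbit. But the normalization of $C_0$ has genus $g-1$. A general line bundle of degree $g-1$ on it has a section that does not vanish at the two preimages of the node, and this section descends for one choice of gluing. This is a contradiction.

Hence $\eps_1\in\frac12+\BZ$. Then $q^{-1/8}\theta_{\eps,\eps'}$ is holomorphic and does not vanish identically over $\Delta$, which proves the second claim.
\end{proof}

\begin{lem}\label{lem:nonseparating}
Near a smooth point of the irreducible curve $C_0$, every form $\eta_{M,u}$ has order $\geq0$.
\end{lem}
\begin{proof}
Multiplication by $r$ on the relative Jacobian is \'etale and surjective, and the same holds for multiplication by $2$. So there are a root $M_0$ and a theta characteristic $\kappa=\tau\eps+\eps'$ that extend to line bundles over $B$. The root $M_0$ need not be admissible. Near a smooth point of $C_0$ we can write $z_{M_0}=w+\tau\eps+\eps'$, where $w$ is a holomorphic lift of $x\mapsto M_0(-x)\otimes\kappa^{-1}$. Put
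\[
\Psi=\Phi_{M_0}/E_{\eps,\eps'}(w).
\]
By \eqref{eq:shift}, $\Psi$ comes from the frame of $\CO(W)$ in which the canonical section equals $\theta_{\eps,\eps'}(w)$. Lemma \ref{lem:half} then shows that $q^{1/8}\Psi$ is a frame of $M_0\otimes D(M_0)^{-1}$. By \eqref{eq:RR},
\[
D(M_0)=e\lambda+\tfrac12t(1-t)\Delta,\qquad \tfrac12t(1-t)=\frac{m^2-1}{8m^2}.
\]
Therefore $\Psi$ has order $-1/(8m^2)$, and $\Psi^m$ has order $-1/(8m)$.

Write $z_M=z_{M_0}+\tau a+b$ with $a,b\in\frac1r\BZ^g$. Lemma \ref{lem:change} and \eqref{eq:shift} give
\[
\eta_{M,u}=\text{const}\cdot\Psi^m\;\Theta^m_{u+a+\eps,\,b+\eps'}(w)\;\sigma_M\;v^{(1-m)/2}.
\]
It remains to check that $\Theta^m_{u+a+\eps,\,b+\eps'}(w)\,\sigma_M$ has order $\geq1/(8m)$. There are three cases.

If $g=4$, then $u_1+a_1+\eps_1\in\frac12+\frac13\BZ$. By \eqref{eq:order} the theta function has order at least $\frac32\cdot\frac1{36}=\frac1{24}$.

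If $g=3$ and $a_1\notin\frac12\BZ$, then $u_1+a_1+\eps_1\in\frac14+\frac12\BZ$. The theta function has order at least $\frac1{16}$, and $\sigma_M$ has order $\geq0$ by (T3).

If $g=3$ and $a_1\in\frac12\BZ$, we look at $\delta_M=\delta_{M_0}-2(\tau a+b)$. The theta characteristic $\delta_{M_0}=\omega^2\otimes M_0^{-2}$ extends over $B$, so its first characteristic lies in $\frac12+\BZ$ by Lemma \ref{lem:half}. Since $2a_1\in\BZ$, the same holds for $\delta_M$. By \eqref{eq:order}, $\sigma_M^2=\varphi_{\delta_M}$ has order at least $\frac18$. Thus $\sigma_M$ has order at least $\frac1{16}$, while the theta function has order $\geq0$.
\end{proof}

\subsection{Holomorphic extension}
Fix a finite index subgroup $\Gamma\subset\Mod_g$ which preserves all the forms $\eta_{M,u}$ and acts trivially on homology modulo $3$. Let $S=\CT/\Gamma$, and let $\ol S$ be the normalization of the stack $\ol\CM_g$ in $S$. The level $3$ cover has a projective compactification carrying a stable curve \cite{Del85}. So we can choose a smooth projective compactification $X\supset S$ with simple normal crossing boundary $\bigcup D_j$ and a morphism $X\to\ol S$.

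\begin{prop}\label{prop:holomorphic}
Every $\eta=\eta_{M,u}$ extends to a holomorphic $1$-form on $X$.
\end{prop}
\begin{proof}
Over a curve with one node, $\ol S$ has a smooth chart $B'\to B$ given by $y^k=q$. The section $\eta$ of $\omega^2$ is single-valued on the family over $B'\setminus\{y=0\}$. It is bounded near the smooth points of the singular fibers. For a non-separating node this is Lemma \ref{lem:nonseparating}. For a separating node it follows from Lemma \ref{lem:separating}, applied to each component in turn, because $\tau$, and hence $\varphi_{\delta_M}$, is holomorphic on $B$. Therefore $\eta$ extends over these points. It extends over the nodes because the total space is normal.

Thus $\eta$ is a section of the pullback of the vector bundle $\pi_*\omega^2=\Omega^1_{\ol\CM_g}(\log\Delta)$ to $\ol S$, away from codimension two. By normality it is a section everywhere. Pulling back to $X$, we see that $\eta$ has at most logarithmic poles.

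Its residues are constants $\rho_j$ satisfying $\sum\rho_j[D_j]=0$ in $H^2(X,\BC)$. The birational morphism $X\to S^*$ contracts every $D_j$, since $S^*\setminus S$ has codimension at least two. By the negativity lemma \cite[Lemma 3.39]{KM}, the classes $[D_j]$ are linearly independent. So all residues vanish.
\end{proof}

\section{Circle-valued Morse functions}\label{sec:morse}

We use the following estimate of Goresky and MacPherson. It is the local step in their Lefschetz theorem for quasi-finite maps from smooth varieties.

\begin{thm}[{\cite[Part II, \S\S4.3--4.4]{GM}}]\label{thm:GM}
Let $Z$ be a closed Whitney stratified analytic subset of a complex manifold, and let $\ol Y\to Z$ be a finite stratified analytic map. Let $Y\subset\ol Y$ be an open union of strata which is smooth of dimension $d$. Let $f\colon Z\to\BR$ be a proper stratified Morse function which is pluriharmonic near its critical points. For $I\subset\BR$, write $Y_I$ for the preimage of $I$ in $Y$. Then for regular values $a<b$, the pair $(Y_{[a,b]},Y_{\{a\}})$ is $(d-1)$-connected.
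\end{thm}

\begin{prop}\label{prop:fibering}
Let $Y$ be a smooth connected aspherical quasi-projective variety of dimension $d\geq1$, and let $\alpha\colon Y\to A$ be a quasi-finite morphism to an abelian variety. Then $\pi_1(Y)$ has an $F_{d-1}$-fibration.
\end{prop}
\begin{proof}
Let $Z$ be the closure of $\alpha(Y)$ and let $\ol Y$ be the normalization of $Z$ in $Y$. By Zariski's main theorem, $Y$ is open in $\ol Y$. Choose algebraic Whitney stratifications for which $\ol Y\to Z$ is stratified and $Y$ is a union of strata.

Put $V=H^0(A,\Omega^1)$, so that $T^*A=A\times V$. The conormal bundle $\Lambda$ of a stratum of $Z$ is smooth of dimension $\dim V$, and $\ol\Lambda\setminus\Lambda$ has smaller dimension. By generic smoothness there is a dense Zariski open cone $V^\circ\subset V$ with the following property. For $\phi\in V^\circ$ and every stratum, $A\times\{\phi\}$ misses $\ol\Lambda\setminus\Lambda$ and meets $\Lambda$ transversally, in finitely many points. This says that the local primitives of $\phi$ have only non-degenerate stratified critical points on $Z$. The same is then true of their real parts.

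The map $\phi\mapsto[\Real\phi]$ is an isomorphism of real vector spaces $V\cong H^1(A,\BR)$. So we can choose $\phi\in V^\circ$ such that $\Real\phi$ has integral periods. Then $\Real\phi=df$ for a real analytic map $f\colon A\to\BR/\BZ$ with finitely many stratified critical points on $Z$. Fix a regular value $s$. We make the critical values distinct by a small perturbation, which is constant near each critical point and does not change $f^{-1}(s)$.

Let $\chi\colon\pi_1(Y)\to\BZ$ be induced by $f\circ\alpha$. The map $\alpha$ extends to a smooth projective compactification $X$ of $Y$, and $\alpha^*\phi$ is a non-zero holomorphic form on $X$. So its real part is non-zero in $H^1(X,\BR)\subset H^1(Y,\BR)$. Hence $\chi\neq0$, and its image is infinite cyclic.

Now pull everything back along $\BR\to\BR/\BZ$. We obtain a cover $\wt Y\to Y$, whose components have fundamental group $\ker\chi$, and a proper stratified Morse function $\wt f\colon\wt Z\to\BR$. Let $F\subset\wt Y$ be the fiber over a lift of $s$. It is the difference of two compact real analytic subsets of $X$, so it has the homotopy type of a finite complex. Apply Theorem \ref{thm:GM} to $\wt f$ and $-\wt f$ on longer and longer intervals. It follows that $(\wt Y,F)$ is $(d-1)$-connected. Up to homotopy, $\wt Y$ is thus obtained from a finite complex by attaching cells of dimension $\geq d$. Since the components of $\wt Y$ are aspherical, $\ker\chi$ is of type $F_{d-1}$.
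\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The unpointed case}
Let $g\in\{3,4\}$ and let $S\subset X$ be as in Proposition \ref{prop:holomorphic}. That proposition shows that the forms $\eta_{M,u}$ are pulled back from $\Alb(X)$. By Proposition \ref{prop:generation} they span every cotangent space of $S$. We obtain

\begin{prop}\label{prop:unpointed}
For $g\in\{3,4\}$, the Albanese map $\alpha\colon S\to\Alb(X)$ is unramified.\qed
\end{prop}

\subsection{The pointed case}

\begin{prop}\label{prop:pointed}
For every $n\geq1$, some connected finite \'etale cover of $\CM_{3,n}$ is a quasi-projective variety with an unramified morphism to an abelian variety.
\end{prop}
\begin{proof}
We first treat $n=1$, using the cover $S$ of $\CM_4$. Fix an elliptic curve $(E,o)$. Attaching $E$ at the marked point gives a map from $\CM_{3,1}$ to the locus of one-nodal curves in $\ol\CM_4$. Over this locus $\ol S$ is smooth, and its reduced boundary is finite and \'etale over the boundary of $\ol\CM_4$. So the map lifts to $S_1\to\ol S$, for a variety $S_1$ which is a connected finite \'etale cover of $\CM_{3,1}$.

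A rational map from a smooth variety to an abelian variety is a morphism. Hence $\alpha$ extends to the smooth locus of $\ol S$, and we get $\alpha_1\colon S_1\to\Alb(X)$. We claim that $\alpha_1$ is unramified.

Let $C_0=E\cup C$ be the curve attached to a point $(C,p)$ of $S_1$. Fix a root $M$, and let $\eta$ be a linear combination of the $\eta_{M,u}$. It is a holomorphic form on the chart $B'$. Its value at $C_0$, as a section of $\omega_{C_0}^2$, therefore lies in the residue-free subspace
\[
H^0(E,\omega_E^2(o))\oplus H^0(C,\omega_C^2(p)).
\]
This subspace is the cotangent space of the boundary. The second summand is the cotangent space of $S_1$, and $\eta|_C$ is the pullback of $\eta$ to $S_1$. So we must show that $\eta\mapsto\eta|_C$ maps onto $H^0(C,\omega_C^2(p))$.

Apply Lemma \ref{lem:separating} with $C_1=E$ and $C_2=C$. Here $\gamma=1$, $\nu=0$ and $c=-\frac13$. The line bundle $M_C=\ol M|_C$ has degree three, and $M_C^3\cong\omega_C^2(p)$. Since $\nu=0$, the divisor of $\eta$ on $C\setminus\{p\}$ is the pullback of the divisor of the corresponding third order theta function under
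\[
C\setminus\{p\}\to\Pic^1(E)\times\Pic^2(C),\qquad x\mapsto\bigl(\ol M|_E,\ M_C(-x)\bigr).
\]
The determinantal divisor on this product is the sum of the pullbacks of the theta divisors $W_E$ and $W_C$. The period matrix is block diagonal, so the functions $\Theta^3_{u,0}$ give a basis of $H^0(\CO(3W_E))\otimes H^0(\CO(3W_C))$.

The system $|3W_E|$ has no base points. By Lemma \ref{lem:surj}, every divisor in $|M_C^3|=|\omega_C^2(p)|$ therefore agrees away from $p$ with the divisor of some $\eta|_C$. A section of $\omega_C^2(p)$ is determined up to a scalar by its divisor away from $p$. This proves the claim.

For general $n$, consider the $n$ maps $\CM_{3,n}\to\CM_{3,1}$ that remember one marked point. Their product is unramified. Let $S_n$ be a component of the pullback of $S_1^n$ along it. Then the composition $S_n\to S_1^n\to\Alb(X)^n$ is unramified.
\end{proof}

Propositions \ref{prop:unpointed} and \ref{prop:pointed} together are the immersion theorem.

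\subsection{The fibrations}

\begin{thm}\label{thm:main}
Let $g=3$ and $n\geq0$, or let $(g,n)=(4,0)$. A finite index subgroup of $\Mod_{g,n}$ has an $F_{d-1}$-fibration, and none has an $F_d$-fibration.
\end{thm}
\begin{proof}
The variety given by the immersion theorem is aspherical of dimension $d$, and its fundamental group has finite index in $\Mod_{g,n}$. So the first claim follows from Proposition \ref{prop:fibering}.

An $F_d$-fibration of a finite index subgroup would force the $d$-th $L^2$-Betti number of $\Mod_{g,n}$ to vanish \cite[Theorem 7.2]{Luc}. But this number is the absolute value of the orbifold Euler characteristic of $\CM_{g,n}$ \cite[Appendix D]{Kid}, which is non-zero \cite{HZ}.
\end{proof}

\begin{cor}
For every $n\geq0$, a finite index subgroup of $\Mod_{4,n}$ has an $F_8$-fibration.
\end{cor}
\begin{proof}
The kernel of $\Mod_{4,n}\to\Mod_4$ is a pure surface braid group, which has a finite classifying space. Pull back an $F_8$-fibration of a finite index subgroup of $\Mod_4$. The new kernel is an extension of a group of type $F_8$ by this braid group, so it is of type $F_8$.
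\end{proof}

\begin{rem}
Proposition \ref{prop:fibering} also applies to a finite \'etale cover of any smooth connected aspherical quasi-projective variety with a quasi-finite map to one of these moduli spaces. For example, the total space of a Kodaira fibration with fibers of genus three maps quasi-finitely to $\CM_{3,1}$. Hence a finite index subgroup of its fundamental group has an algebraic fibration.
\end{rem}

\subsection{Rational points}
Let $S\to\CM_{g,n}$ be as in the immersion theorem. Being a finite \'etale cover of $\CM_{g,n}$, it has a model over a number field $K_0$.

\begin{cor}\label{cor:rational}
For every finite extension $K$ of $K_0$, the set $S(K)$ is not Zariski dense in $S$.
\end{cor}
\begin{proof}
We may assume that $S(K)$ is non-empty. Then the Albanese map $\alpha$ of a smooth compactification of $S$ is defined over $K$. It is unramified on $S$ by its universal property. Let $Z$ be the closure of $\alpha(S)$.

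Suppose that $Z$ is a translate of an abelian subvariety. Then $S\to Z$ is \'etale, so the canonical bundle of $S$ is trivial. Taking norms, the canonical class $13\lambda+\sum\psi_j$ of $\CM_{g,n}$ is torsion. This is impossible, since $\Pic(\CM_{g,n})$ is freely generated by $\lambda$ and the $\psi_j$ for $g\geq3$ \cite{AC}.

By Faltings' theorem \cite{Fal}, $Z(K)$ lies in a finite union of translates of abelian subvarieties contained in $Z$. Each of them is a proper subvariety of $Z$, and the claim follows.
\end{proof}

\begin{thebibliography}{Del87}

\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{The Picard groups of the moduli spaces of curves}, Topology \textbf{26} (1987), 153--171.

\bibitem[ACG]{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[Bri]{Bri} M.~Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, in: Geometry of Riemann surfaces, London Math. Soc. Lecture Note Ser. 368, 2010, 1--14.

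\bibitem[CEP]{CEP} T.~Church, M.~Ershov and A.~Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. \textbf{24} (2022), 2875--2914.

\bibitem[Del85]{Del85} P.~Deligne, \emph{Le lemme de Gabber}, Ast\'erisque \textbf{127} (1985), 131--150.

\bibitem[Del87]{Del87} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987), 93--177.

\bibitem[DPS]{DPS} A.~Dimca, S.~Papadima and A.~Suciu, \emph{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. \textbf{629} (2009), 89--105.

\bibitem[EH]{EH} M.~Ershov and S.~He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. \textbf{167} (2018), 1713--1759.

\bibitem[EY]{EY} T.~Eguchi and S.-K.~Yang, \emph{$N=2$ superconformal models as topological field theories}, Modern Phys. Lett. A \textbf{5} (1990), 1693--1701.

\bibitem[Fal]{Fal} G.~Faltings, \emph{The general case of S.~Lang's conjecture}, in: Barsotti Symposium in Algebraic Geometry, Academic Press, 1994, 175--182.

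\bibitem[Fay]{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[Fis]{Fis} S.~Fisher, \emph{Improved algebraic fibrings}, Compos. Math. \textbf{160} (2024), 2203--2227.

\bibitem[FV]{FV} S.~Friedl and S.~Vidussi, \emph{Virtual algebraic fibrations of K\"ahler groups}, Nagoya Math. J. \textbf{243} (2021), 42--60.

\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Hai]{Hai} R.~Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in: Current topics in complex algebraic geometry, MSRI Publ. 28, 1995, 97--143.

\bibitem[HZ]{HZ} J.~Harer and D.~Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. \textbf{85} (1986), 457--485.

\bibitem[Igu]{Igu} J.~Igusa, \emph{Theta functions}, Springer, 1972.

\bibitem[Iva]{Iva} N.~Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. \textbf{74} (2006), 71--80.

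\bibitem[Kid]{Kid} Y.~Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008), no.~916.

\bibitem[Kie]{Kie} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Kor]{Kor} M.~Korkmaz, \emph{On cofinite subgroups of mapping class groups}, Turkish J. Math. \textbf{27} (2003), 115--123.

\bibitem[LIP]{LIP} C.~Llosa Isenrich and P.~Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. \textbf{235} (2024), 233--254.

\bibitem[L\"uc]{Luc} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[McM]{McM} C.~McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. \textbf{151} (2000), 327--357.

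\bibitem[PP]{PP} G.~Pareschi and M.~Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. \textbf{16} (2003), 285--302.

\bibitem[Put]{Put} A.~Putman, \emph{A note on the abelianizations of finite-index subgroups of the mapping class group}, Proc. Amer. Math. Soc. \textbf{138} (2010), 753--758.

\bibitem[Sim]{Sim} C.~Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. \textbf{87} (1993), 99--113.

\bibitem[Sta]{Sta} J.~Stallings, \emph{On fibering certain $3$-manifolds}, in: Topology of $3$-manifolds and related topics, Prentice-Hall, 1962, 95--100.

\bibitem[VV]{VV} E.~Verlinde and H.~Verlinde, \emph{Chiral bosonization, determinants and the string partition function}, Nuclear Phys. B \textbf{288} (1987), 357--396.

\bibitem[Wat]{Wat} G.~Waterson, \emph{Bosonic construction of an $N=2$ extended superconformal theory in two dimensions}, Phys. Lett. B \textbf{171} (1986), 77--80.

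\end{thebibliography}

\end{document}
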